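\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Pcal}{{\mathcal P}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
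\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Lifshitz tails at singular band edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the integrated density of states of an Anderson-type perturbation of a periodic operator near a band edge.
No nondegeneracy is assumed: the band function may vanish to high order on a singular set, and several bands may touch there.
We show that there is a Lifshitz tail in every dimension.
In dimensions up to three we show that the Lifshitz exponent exists and is rational.
It is the decay rate of the volume of the largest parallelepiped inside the sublevel sets of the band function.
Earlier results, due to Klopp and to Klopp and Wolff, cover nondegenerate edges and the plane.
The proof treats the band function by resolution of singularities and stratification, and rests on an uncertainty principle for subanalytic sets.
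\end{abstract}

\section{Introduction and main results}

Let $H_0$ be a $\Z^d$-periodic self-adjoint operator on $L^2(\X)$, where $\X = \R^d$ or $\X = \Z^d$.
Consider the random operator
\begin{equation} \label{eq:model}
H_\omega = H_0 + V_\omega, \qquad V_\omega = \sum_{n \in \Z^d} \omega_n \, u(\cdot - n).
\end{equation}
On $\R^d$ we take $H_0 = -\Delta + W$ with $W$ real, bounded, and periodic.
The function $u \ge 0$ is bounded, has compact support, and is bounded away from zero on some ball.
On $\Z^d$ we take for $H_0$ a convolution operator whose symbol is real-valued, real-analytic, and nonconstant, and we set $u = \one_{\{0\}}$.
The $\omega_n$ are i.i.d.\ with values in $[0,1]$, are not almost surely zero, and satisfy
\begin{equation} \label{eq:single-site}
\lim_{\eps \to 0} \eps^\eta \log \Prob(\omega_0 \le \eps) = 0 \quad \text{for every } \eta > 0.
\end{equation}
Bernoulli and uniform variables are examples.

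We place the origin of energy at a lower band edge whose gap survives the disorder.
That is, with $U = \sum_n u(\cdot - n)$, we assume that for some $a \in (0,1]$,
\begin{equation} \label{eq:gap}
0 \in \sigma(H_0) \qquad \text{and} \qquad \sigma(H_0 + tU) \cap (-a,0) = \emptyset \text{ for all } t \in [0,1].
\end{equation}
This holds at the bottom of the spectrum, and above any gap of $H_0$ wider than $\|U\|_\infty$.
The density of states is the measure $\nu(I) = \E \tr(\one_Q \one_I(H_\omega) \one_Q)$, where $Q = [0,1)^d \cap \X$.
Our aim is to find the rate at which
\[
N(\eps) = \nu([0,\eps])
\]
decays as $\eps \to 0$.

\citet{Lifshitz1965} predicted that the decay is exponential in a negative power of $\eps$.
Such behavior is called a \emph{Lifshitz tail}, and the power is the \emph{Lifshitz exponent}.
The answer depends on the \emph{band function} $h(\theta)$, which is the symbol of $H_0$ when $\X = \Z^d$, and the lowest nonnegative Floquet eigenvalue at quasimomentum $\theta$ when $\X = \R^d$.
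If the zeros of $h$ are nondegenerate, the exponent is $d/2$.
For a general edge in dimension $d \ge 3$ it has, to our knowledge, remained open whether there is a Lifshitz tail at all.
The history is reviewed in Section~\ref{sec:history}.

A heuristic look at an example shows what is involved.
On $\Z^3$, let
\begin{equation} \label{eq:example}
h(\theta) = \Big( \tfrac52 - \cos\theta_1 - \cos\theta_2 - \cos\theta_3 \Big)^2,
\end{equation}
which vanishes on a strictly convex surface.
A state of energy $\eps$ has its momentum essentially in $\{h \le \eps\}$, a shell of thickness $\eps^{1/2}$.
It must also sit in a region where the potential is nearly zero, and emptying $K$ sites has probability about $e^{-cK}$.
There are three natural guesses for $K$.
\begin{itemize}
\item A ball of radius $\eps^{-1/2}$ carries such a state. This gives the classical value $K \approx \eps^{-3/2}$.
\item The usual uncertainty principle only says that $K$ is at least the reciprocal of the volume of the shell. This would allow $K \approx \eps^{-1/2}$.
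\item The shell contains a box with sides $\eps^{1/4}, \eps^{1/4}, \eps^{1/2}$. A wave packet with momentum in this box lives on the dual box, a long tube. This gives $K \approx \eps^{-1}$.
\end{itemize}
The third guess is the right one.
To prove it, one must rule out every other region, however irregular, and every superposition of wave packets.
In general one must do so when the zero set of $h$ has singularities, pieces of different dimensions, and varying orders of vanishing.

We approach this with an uncertainty principle for subanalytic sets.
We read off the volume of the sublevel sets of $h$ from a resolution of singularities, as \citet{Larsson2026} does for Langevin dynamics in a nonnegative real-analytic potential.
No classification of singularities is needed.
Here the role of the potential is played by $h$, in momentum space.

To state the result, let
\[
S_\eps = \{\theta \in [-2\pi,2\pi]^d \colon h(\theta) \le \eps\}.
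\]
A \emph{box} is the image of $[0,1]^d$ under an invertible affine map.
We write $b(S)$ for the supremum of the volumes of the boxes contained in a set $S$, with $b(S) = 0$ if there are none.
In Section~\ref{sec:types} we show that
\begin{equation} \label{eq:exponents}
\vol(S_\eps) \asymp \eps^\lambda |\log \eps|^{m-1} \qquad \text{and} \qquad b(S_\eps) \asymp \eps^\kappa, \qquad \eps \to 0,
\end{equation}
for an integer $m \ge 1$ and rational numbers $0 < \lambda \le \kappa \le d/2$.
In the language of \citet{Larsson2026}, $(\lambda,m)$ is the deepest \emph{singularity type} on the zero set, and $\lambda$ is its local learning coefficient.
We call $\kappa$ the \emph{box exponent}.
In \eqref{eq:example} one has $\lambda = 1/2$ and $\kappa = 1$.
The following theorem combines our two main results, Theorem~\ref{thm:uncertainty} and Theorem~\ref{thm:ids}.

\begin{theorem} \label{thm:main}
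Assume \eqref{eq:single-site} and \eqref{eq:gap}.
In every dimension $d$ there is $c > 0$ such that, for every $\eta > 0$ and all sufficiently small $\eps$,
\begin{equation} \label{eq:main-bounds}
\exp\big(-\eps^{-\kappa-\eta}\big) \le N(\eps) \le \exp\big(-c\, \eps^{-\lambda} |\log \eps|^{1-m}\big).
\end{equation}
If $d \le 3$, or if $\lambda = \kappa$, then the Lifshitz exponent exists and equals the box exponent:
\begin{equation} \label{eq:main-limit}
\lim_{\eps \to 0} \frac{\log |\log N(\eps)|}{\log \eps} = -\kappa.
\end{equation}
\end{theorem}

The link between the geometry of $S_\eps$ and the disorder is the quantity
\begin{equation} \label{eq:M}
M(S) = \sup\big\{ \|f\|_{L^4(\R^d)} \colon \|f\|_{L^2(\R^d)} \le 1, \ \hat f = 0 \text{ a.e.\ outside } S \big\}.
\end{equation}
We prove in every dimension that $N(\eps) \le C\exp(-c/M(S_{C\eps})^4)$.
The elementary bound $M(S)^4 \le C \vol(S)$ then gives the upper bound in \eqref{eq:main-bounds}.
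For $d \le 3$ we show that $\vol(S)$ may essentially be replaced by $b(S)$, uniformly over any bounded subanalytic family of sets.
This gives \eqref{eq:main-limit}.

The introduction ends with a discussion of earlier work.
Section~\ref{sec:types} describes the band function and proves \eqref{eq:exponents}.
Section~\ref{sec:uncertainty} compares $M(S)$ with $b(S)$, and Section~\ref{sec:ids} bounds the density of states.
The appendices state the results we quote on subanalytic sets (Appendix~\ref{app:suban}) and on decoupling and concentration (Appendix~\ref{app:ineq}), and treat the passage to finite volume (Appendix~\ref{app:periodic}).
The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on the model and on $\eta$, but not on $\eps$, $\delta$, or $L$.

\subsection{Internal Lifshitz tails and degenerate edges} \label{sec:history}

At the bottom of the spectrum of $-\Delta + W$ the band function has a single nondegenerate zero, and Lifshitz tails are classical; see \citet{KirschSimon1986} and the survey of \citet{KirschMetzger2007}.
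At an internal edge there is no positive ground state, and little is known about the shape of $h$; see \citet{Kuchment2016}.
The one-dimensional case was treated by \citet{Mezincescu1993}.
In any dimension, \citet{Klopp1999} proved that the Lifshitz exponent is $d/2$ exactly when the density of states of $H_0$ has its nondegenerate behavior, which in our notation means $\lambda = d/2$.

The work nearest to ours is that of \citet{KloppWolff2002}, who consider degenerate edges for $d = 2$.
They prove that there is a Lifshitz tail, and when the edge comes from a simple, hence analytic, Floquet eigenvalue they compute the exponent from Newton polygons.
See also the review of \citet{Klopp2002}.
Theorem~\ref{thm:main} extends the first result to all dimensions.
It extends the second to dimension three, with no simplicity assumption.
Localization near degenerate edges is known in all dimensions by \citet{SeelmannTaufer2020}, whose argument uses quantitative unique continuation and bypasses Lifshitz tails.

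Several ingredients of the proof come from elsewhere.
Periodic approximation, and the reduction to a spectral subspace of $H_0$, are due to \citet{Klopp1999}.
That the problem is governed by an uncertainty principle is a theme of \citet{KloppWolff2002}.
Our use of a matrix concentration inequality to sample a subspace goes back to \citet{Rudelson1999}.
Wave packets on inscribed boxes are the Knapp examples of Fourier restriction theory, and their sharpness for a fixed surface in $\R^3$ is the subject of \citet{IkromovMuller2016}.
The main analytic input of Section~\ref{sec:uncertainty} is the decoupling theorem for smooth surfaces of \citet{GMO2024}, which builds on \citet{BourgainDemeter2015} and \citet{LiYang2021}.
\citet{Li2022} used decoupling to prove $L^2$ restriction estimates for smooth surfaces.

We note the scope and the limits of the result.
\begin{itemize}
\item For $d \ge 4$ and $\lambda < \kappa$ we do not prove that the limit in \eqref{eq:main-limit} exists. We only show that all limit points lie in $[-\kappa,-\lambda]$. The restriction on the dimension enters through the decoupling theorem alone.
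\item The condition $\lambda = \kappa$ covers many degenerate edges in every dimension. It holds if near each zero $h$ is comparable to a sum of squares of monomials, in affine coordinates centered at that zero. Indeed, up to a set of volume $O(\eps^d)$, the set $S_\eps \cap [-\pi,\pi]^d$ is then covered by $O(|\log\eps|^d)$ dyadic boxes contained in $S_{C\eps}$.
\item We do not identify the factor $\eps^{o(1)}$ in $\log N(\eps)$, and we do not treat single-site potentials of long range.
\end{itemize}

\section{Singularity types and the band function} \label{sec:types}

We first recall the Floquet decomposition; see \citet{Kuchment2016}.
If $\X = \R^d$, let $H(\theta) = (-\ii\nabla + \theta)^2 + W$ act on $\Hcal = L^2(\R^d/\Z^d)$.
If $\X = \Z^d$, let $H(\theta)$ be the value of the symbol, acting on $\Hcal = \C$.
Suppose the measurable set $\Omega \subset \R^d$ projects injectively to $\R^d/2\pi\Z^d$.
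For $w \in L^2(\Omega;\Hcal)$, the function
\begin{equation} \label{eq:floquet}
\psi(x) = \int_\Omega e^{\ii\theta \cdot x} w_\theta(x) \, d\theta \quad \text{satisfies} \quad \|\psi\|^2 = (2\pi)^d \int_\Omega \|w_\theta\|^2 d\theta,
\end{equation}
and $H_0$ acts on $\psi$ by applying $H(\theta)$ to $w_\theta$.
The ordered eigenvalues of $H(\theta)$ are continuous and $2\pi\Z^d$-periodic, and their ranges make up $\sigma(H_0)$.
By \eqref{eq:gap}, the number $j_0$ of negative eigenvalues does not depend on $\theta$.
The band function $h$ is the eigenvalue of index $j_0+1$.
Its zero set $Z = \{h = 0\}$ is nonempty.

\begin{lemma} \label{lem:band}
The band function has the following properties.
\begin{enumerate}[label=(\roman*)]
\item \label{band:matrix} Near any $\theta_0$ there is a real-analytic orthonormal family $w_1(\theta),\ldots,w_r(\theta)$ in $\Hcal$ spanning an invariant subspace of $H(\theta)$. On it $H(\theta)$ has a real-analytic Hermitian matrix $A(\theta)$ with smallest eigenvalue $h(\theta)$, and $A(\theta_0) = h(\theta_0) I$.
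\item \label{band:regular} The function $h$ is Lipschitz, and its restriction to any cube is definable in the sense of Appendix~\ref{app:suban}. The set $Z$ has measure zero, and $h(\theta) = O(|\theta-\theta_0|^2)$ for each $\theta_0 \in Z$.
\item \label{band:ucp} There are $c_0, \delta_0 > 0$ such that $\langle w, Uw \rangle \ge c_0 \|w\|^2$ for all $\theta \in [-\pi,\pi]^d$ and all $w \in \ran \one_{[0,\delta_0]}(H(\theta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Z^d$ everything is immediate, so let $\X = \R^d$.

\ref{band:matrix}: The Riesz projection for a small circle around $h(\theta_0)$ is analytic in $\theta$.
Apply it to a basis of the eigenspace at $\theta_0$ and orthonormalize.
The first $j_0$ eigenvalues are at most $-a$, so $h(\theta)$ is the smallest eigenvalue inside the circle.

\ref{band:regular}: The first sentence follows from \ref{band:matrix} and periodicity.
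If $Z$ had positive measure, zero would be an eigenvalue of $H_0$.
But the spectrum of $H_0$ is absolutely continuous \citep{Thomas1973,Kuchment2016}.
If $\theta_0 \in Z$, then $A \ge 0$ and $A(\theta_0) = 0$, so the first derivatives of $A$ vanish at $\theta_0$.

\ref{band:ucp}: Otherwise there are $\theta_k \to \theta$ and unit vectors $v_k$ with $H(\theta_k)v_k \to 0$ and $\langle v_k, Uv_k\rangle \to 0$.
The $v_k$ are bounded in the Sobolev space $H^2$.
A subsequence thus converges in $\Hcal$ to a unit vector $v$ with $H(\theta)v = 0$, and $v$ vanishes on a ball.
This contradicts unique continuation for $-\Delta + W$.
\end{proof}

Where bands touch, $h$ need not be analytic.
It is however comparable to a quotient of nonnegative analytic functions, and this is enough to monomialize it as in \citet[Section~2]{Larsson2026}.

\begin{lemma} \label{lem:exponents}
The relations \eqref{eq:exponents} hold for an integer $m \ge 1$ and rational numbers $0 < \lambda \le \kappa \le d/2$.
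\end{lemma}

\begin{proof}
Fix $\theta_0 \in Z$ and let $A$ be as in Lemma~\ref{lem:band}\ref{band:matrix}.
Let $F_1 = \det A$, and let $F_2$ be the sum of the principal minors of order $r-1$, with $F_2 = 1$ if $r = 1$.
Outside the nullset $Z$ both functions are positive, and
\[
\frac1h \le \tr A^{-1} = \frac{F_2}{F_1} \le \frac rh.
\]
Apply the resolution theorem, Appendix~\ref{app:suban}\ref{sub:resolution}, to $F_1F_2$, and call the resulting map $\varpi$.
An analytic germ that divides a monomial is a monomial times a unit.
Hence each point of $\varpi^{-1}(\theta_0)$ is the center of a coordinate cube on which
\[
h \circ \varpi \asymp \prod_{i=1}^d |y_i|^{k_i} \qquad \text{and} \qquad |\det D\varpi| \asymp \prod_{i=1}^d |y_i|^{l_i}
\]
with integer exponents and $l_i \ge 0$.
The $k_i$ are nonnegative because $h$ is bounded.
They are not all zero because $h(\theta_0) = 0$.
Direct integration shows that this cube contributes to the volume of $\{h \le \eps\}$ an amount comparable to $\eps^{\lambda'} |\log\eps|^{m'-1}$.
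Here $\lambda'$ is the minimum of $(l_i+1)/k_i$ over the indices with $k_i > 0$, and $m'$ is the number of indices attaining it.

By properness, the images of finitely many such cubes cover a neighborhood of $Z \cap [-\pi,\pi]^d$.
On the rest of $[-\pi,\pi]^d$ the function $h$ is bounded away from zero.
By periodicity, the first relation in \eqref{eq:exponents} holds with $(\lambda,m)$ the pair $(\lambda',m')$ of slowest decay.

The function $\eps \mapsto b(S_\eps)$ is definable.
By Lemma~\ref{lem:band}\ref{band:regular} it satisfies $c\,\eps^{d/2} \le b(S_\eps) \le \vol(S_\eps)$ for small $\eps$.
The remaining claims follow from Appendix~\ref{app:suban}\ref{sub:puiseux}.
\end{proof}

\section{An uncertainty principle for subanalytic sets} \label{sec:uncertainty}

We now study the constant $M(S)$ in \eqref{eq:M} for bounded measurable $S \subset \R^d$.
It is monotone in $S$.
For any invertible affine map $T$ we have
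\begin{equation} \label{eq:M-rules}
M(S \cup S') \le M(S) + M(S'), \quad M(TS)^4 = |\det T| \, M(S)^4, \quad M(S)^4 \le C\vol(S).
\end{equation}
The last bound follows from $\|f\|_4^4 \le \|f\|_\infty^2 \|f\|_2^2$ and $\|f\|_\infty \le C\|\hat f\|_1$.
Monotonicity and the scaling rule give
\begin{equation} \label{eq:knapp}
M(S)^4 \ge c\, b(S).
\end{equation}
In low dimensions, and for sets of bounded complexity, this can almost be reversed.

\begin{theorem} \label{thm:uncertainty}
Let $d \le 3$ and $0 < \eta < 1/4$.
Let $\Scal$ be a definable family of subsets of a fixed cube in $\R^d$.
Then there is a constant $C$ such that
\[
M(S) \le C\, b(S)^{1/4 - \eta}, \qquad S \in \Scal.
\]
\end{theorem}

\begin{remark}
By H\"older's inequality, a function with spectrum in $S$ cannot have half of its $L^2$ mass on a set of volume less than $c\,b(S)^{-1+4\eta}$.
This is the sense in which the theorem is an uncertainty principle.
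Some restriction on $S$ is necessary, since a set of positive measure may contain no box.
\end{remark}

The proof zooms in on a box where $S$ is nearly extremal for $M$.
We show that after rescaling this box to the unit cube, $S$ cannot be close to a set of lower dimension, since one could then zoom in further.
To express this, fix $\eta$ and put
\[
M_\eta(S) = \sup\big\{ \vol(R)^{-\eta} M(S \cap R) \colon R \text{ is a box with } \vol(R) \le 1 \big\}.
\]
This is finite by \eqref{eq:M-rules}.

\begin{definition}
A compact set $\Sigma \subset \R^3$ is \emph{negligible} if for every $\gamma > 0$ it has an open neighborhood $O$ such that $M(S \cap O) \le \gamma M_\eta(S)$ for all bounded measurable $S$.
\end{definition}

By \eqref{eq:M-rules}, a finite union of negligible sets is negligible.

\begin{lemma} \label{lem:negligible}
Every compact definable set $\Sigma \subset \R^3$ of dimension at most two is negligible.
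\end{lemma}

\begin{proof}
\textit{Step 1.}
Suppose that, in some affine coordinates, $\Sigma$ is a compact subset of the graph over $(0,1)^2$ of a function $\phi \in C^\infty(\R^2)$.
Let
\[
O = \{(\xi',\xi_3) \colon \xi' \in (0,1)^2, \ |\xi_3 - \phi(\xi')| < \delta\},
\]
and let $f \in L^2$ have spectrum in $S \cap O$.
Apply Theorem~\ref{thm:decoupling} with $\eta/2$ in place of $\eta$.
For $P \in \Pcal$, the piece $f_P$ has spectrum in $S \cap R_P$, where
\[
R_P = \{(\xi',\xi_3) \colon \xi' \in [0,1]^2, \ |\xi_3 - \ell_P(\xi')| \le C\delta\}
\]
is a box of volume at most $C\delta$.
For small $\delta$ we thus have $\|f_P\|_4 \le C\delta^\eta M_\eta(S) \|f_P\|_2$.
The decoupling inequality and the overlap bound give
\[
\|f\|_4 \le C \delta^{\eta/2} M_\eta(S) \Big( \sum_{P \in \Pcal} \|f_P\|_2^2 \Big)^{1/2} \le C \delta^{\eta/4} M_\eta(S) \|f\|_2.
\]
The constant does not depend on $S$ or $\delta$, so $\Sigma$ is negligible.

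\textit{Step 2.}
Suppose $\Sigma$ is a compact subset of a smooth submanifold of dimension at most two.
Such a manifold is locally contained in a smooth surface.
Hence $\Sigma$ is a finite union of sets as in Step~1, and is negligible.

\textit{Step 3.}
We argue by induction on $k = \dim \Sigma$, starting from the empty set.
By Appendix~\ref{app:suban}\ref{sub:strata} there is a compact definable $\Sigma' \subset \Sigma$ of smaller dimension such that $\Sigma \setminus \Sigma'$ is a $k$-dimensional submanifold.
Given $\gamma$, the induction hypothesis provides a neighborhood $O'$ of $\Sigma'$ that works for $\gamma/2$.
The set $\Sigma \setminus O'$ is a compact subset of $\Sigma \setminus \Sigma'$.
By Step~2 it has a neighborhood $O''$ that works for $\gamma/2$.
Then $O' \cup O''$ works for $\Sigma$ and $\gamma$.
\end{proof}

The next lemma turns this statement about a single set into one that is uniform over a family.

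\begin{lemma} \label{lem:ball}
Let $\Scal'$ be a definable family of subsets of $[0,1]^3$.
There is $\rho > 0$ such that every nonempty $S \in \Scal'$ with $M_\eta(S) \le 2M(S)$ contains a ball of radius $\rho$.
Here we disregard sets with $M(S) = 0$.
\end{lemma}

\begin{proof}
If not, there are $S_j \in \Scal'$ with $M(S_j) > 0$ and $M_\eta(S_j) \le 2M(S_j)$ that contain no ball of radius $1/j$.
Every point of $S_j$ is then within distance $1/j$ of the boundary $\partial S_j$.
These boundaries are nonempty compact sets of dimension at most two, and they belong to a definable family.
Along a subsequence they converge in the Hausdorff metric to a compact set $\Sigma$.
By Appendix~\ref{app:suban}\ref{sub:limits}, $\Sigma$ is definable and has dimension at most two.

Let $O$ be the neighborhood of $\Sigma$ that Lemma~\ref{lem:negligible} gives for $\gamma = 1/4$.
For large $j$ in the subsequence we have $S_j \subset O$.
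Therefore $M(S_j) \le M_\eta(S_j)/4 \le M(S_j)/2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uncertainty}]
First let $d = 3$, and let $R_0$ be the cube containing the members of $\Scal$.
The sets $T^{-1}(S) \cap [0,1]^3$, with $S \in \Scal$ and $T$ invertible and affine, form a definable family $\Scal'$.
Let $\rho$ be the radius given by Lemma~\ref{lem:ball}.

Fix $S \in \Scal$ with $M(S) > 0$.
For a box $R$, put $F(R) = \vol(R)^{-\eta} M(S \cap R)$.
By \eqref{eq:M-rules},
\begin{equation} \label{eq:F-bound}
F(R) \le C \vol(R)^{1/4-\eta}.
\end{equation}
So $F$ is bounded on the boxes of volume at most $\vol(R_0)$.
Choose such a box $R = T([0,1]^3)$ at which $F$ is at least half its supremum, and let $S' = T^{-1}(S) \cap [0,1]^3$.
For any box $R'$ of volume at most one, the scaling rule yields
\[
\vol(R')^{-\eta} M(S' \cap R') \le \vol(R)^{\eta-1/4} F(TR') \le 2\vol(R)^{\eta-1/4} F(R) = 2M(S').
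\]
Thus $M_\eta(S') \le 2M(S')$.
Also $M(S') > 0$, since $2F(R) \ge F(R_0) > 0$.
By Lemma~\ref{lem:ball}, $S'$ contains a ball of radius $\rho$, and hence a cube of side $\rho$.
It follows that $b(S) \ge \rho^3 \vol(R)$.
Together with \eqref{eq:F-bound} this gives
\[
M(S) = \vol(R_0)^\eta F(R_0) \le C F(R) \le C\, b(S)^{1/4-\eta}.
\]

For $d < 3$, apply this result to the sets $\widetilde S = S \times [0,1]^{3-d}$.
Tensor products show that $M(S) \le CM(\widetilde S)$.
A box in $\widetilde S$ projects onto a convex subset of $S$ of at least the same volume.
By John's ellipsoid theorem this convex set contains a box of comparable volume, so $b(\widetilde S) \le C\,b(S)$.
\end{proof}

\section{The density of states} \label{sec:ids}

We return to the operator \eqref{eq:model}.
The dimension is now arbitrary.

\begin{theorem} \label{thm:ids}
For every $\eta > 0$ and all sufficiently small $\eps$,
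\[
\exp\big(-\eps^{-\kappa-\eta}\big) \le N(\eps) \le C \exp\big( -c / M(S_{C\eps})^4 \big),
\]
where $c$ and $C$ do not depend on $\eta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds \eqref{eq:main-bounds} follow from Theorem~\ref{thm:ids}, \eqref{eq:M-rules}, and \eqref{eq:exponents}.
They imply \eqref{eq:main-limit} when $\lambda = \kappa$.
If $d \le 3$, we apply Theorem~\ref{thm:uncertainty} to the definable family $\{S_\eps\}$.
It gives $M(S_\eps)^4 \le C\eps^{\kappa(1-4\eta)}$ for every small $\eta > 0$, and \eqref{eq:main-limit} follows from Theorem~\ref{thm:ids}.
\end{proof}

The upper bound in Theorem~\ref{thm:ids} is proved on the torus $\X/L\Z^d$, for a large integer $L$.
Let $\Lambda = \Z^d/L\Z^d$, and for $n \in \Lambda$ let $u_n$ be the periodization of $u(\cdot - n)$.
Let $H_0^L$ be the operator induced by $H_0$ on the torus, and put
\[
H^L_\omega = H_0^L + V^L_\omega, \qquad V^L_\omega = \sum_{n \in \Lambda} \omega_n u_n, \qquad \omega \in [0,1]^\Lambda.
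\]
On the torus the integral \eqref{eq:floquet} becomes a sum over $\Theta = (2\pi/L)\Z^d \cap [-\pi,\pi)^d$.
Both $H_0^L$ and $U$ act on each term separately.
In particular $\sigma(H_0^L + tU) \subset \sigma(H_0 + tU)$, so by \eqref{eq:gap} no eigenvalue of $H_0^L + tU$ crosses $(-a,0)$ as $t$ goes from $0$ to $1$.
Since $H_0^L \le H^L_\omega \le H_0^L + U$, we conclude that
\begin{equation} \label{eq:count}
\text{\parbox{.75\textwidth}{the first $j_0L^d$ eigenvalues of $H^L_\omega$ are at most $-a$, and all the others are nonnegative.}}
\end{equation}

In the next three lemmas $\delta > 0$ is sufficiently small, and
\begin{equation} \label{eq:range}
\delta^{-2} \le L \le \delta^{-2d-5}, \qquad \Pi = \one_{[0,\delta]}(H_0^L).
\end{equation}
Since $h$ is Lipschitz, the set $S_{2\delta}$ then contains the cube of side $2\pi/L$ centered at any point of $\Theta \cap S_\delta$.
The first lemma says that a state of low energy is spread over many sites.

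\begin{lemma} \label{lem:spread}
Every unit vector $\psi \in \ran \Pi$ satisfies
\[
\sum_{n \in \Lambda} \langle \psi, u_n \psi \rangle^2 \le C M(S_{2\delta})^4.
\]
\end{lemma}

\begin{proof}
Consider a trigonometric polynomial $g(x) = \sum_{\theta \in \Theta \cap S_\delta} g_\theta e^{\ii\theta \cdot x}$.
Fix a Schwartz function $\chi$ on $\R^d$ with spectrum in the unit ball and $|\chi| \ge 1$ on $[0,1]^d$.
Let $G(x) = \chi(x/L) g(x)$.
The terms of $G$ have disjoint spectra contained in $S_{2\delta}$, so
\[
\|G\|_2^2 = \|\chi\|_2^2 \, L^d \sum_\theta |g_\theta|^2 = \|\chi\|_2^2 \, \|g\|^2_{\ell^2(\Lambda)}.
\]
The spectrum of $G$ lies in a fixed cube.
Thus $G$ equals its convolution with a fixed Schwartz function, which implies $\|G\|_{\ell^4(\Z^d)} \le C\|G\|_4$.
We obtain
\begin{equation} \label{eq:discrete}
\|g\|_{\ell^4(\Lambda)} \le C\|G\|_4 \le C M(S_{2\delta}) \|g\|_{\ell^2(\Lambda)}.
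\end{equation}

Only quasimomenta in $\Theta \cap S_\delta$ occur in $\psi$.
So \eqref{eq:discrete} applies to $n \mapsto \psi(x+n)$ for almost every $x$.
Since $\langle \psi, u_n\psi\rangle = \int_\X u(x) |\psi(x+n)|^2 dx$, Minkowski's inequality gives
\[
\Big( \sum_{n \in \Lambda} \langle \psi, u_n\psi \rangle^2 \Big)^{1/2} \le \int_\X u(x) \|\psi(x+\cdot)\|^2_{\ell^4(\Lambda)} dx \le C M(S_{2\delta})^2 \langle \psi, U\psi \rangle. \qedhere
\]
\end{proof}

We deduce that with very high probability the potential acts on all such states at once.
The volume asymptotics give this with probability one half, and concentration of measure does the rest.

\begin{lemma} \label{lem:sampling}
There is $c_1 > 0$ such that $\Pi V^L_\omega \Pi \ge c_1 \Pi$ outside an event of probability at most $2\exp(-c/M(S_{2\delta})^4)$.
\end{lemma}

\begin{proof}
The number of eigenvalues of $H(\theta)$ in $[0,1]$ is bounded in $\theta$.
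Hence $\rank \Pi \le C\,|\Theta \cap S_\delta| \le CL^d \vol(S_{2\delta})$.
As $\Pi$ commutes with lattice translations,
\[
\|\Pi u_n \Pi\| \le \tr(\Pi u_n \Pi) = L^{-d} \tr(\Pi U \Pi) \le C\vol(S_{2\delta}).
\]
Put $c_1 = c_0\,\E[\omega_0]/4$.
By Lemma~\ref{lem:band}\ref{band:ucp}, $\E[\Pi V^L_\omega \Pi] = \E[\omega_0]\, \Pi U \Pi \ge 4c_1 \Pi$.
Consider the closed convex set
\[
\mathcal G = \{\omega \in [0,1]^\Lambda \colon \Pi V^L_\omega \Pi \ge 2c_1 \Pi\}.
\]
Theorem~\ref{thm:chernoff}, applied on $\ran\Pi$, shows that
\[
\Prob(\omega \notin \mathcal G) \le CL^d \exp\big(-c/\vol(S_{2\delta})\big).
\]
By \eqref{eq:exponents} and \eqref{eq:range}, this is at most $1/2$ for small $\delta$.

For any $\omega, \omega'$, Lemma~\ref{lem:spread} and the Cauchy--Schwarz inequality give
\[
\|\Pi (V^L_\omega - V^L_{\omega'}) \Pi\| \le C M(S_{2\delta})^2 \, |\omega - \omega'|,
\]
with the Euclidean norm on the right.
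So $\Pi V^L_\omega \Pi \ge c_1\Pi$ unless $\dist(\omega,\mathcal G) \ge c/M(S_{2\delta})^2$.
The claim now follows from Theorem~\ref{thm:talagrand}.
\end{proof}

\begin{lemma} \label{lem:lifting}
There is $c_2 > 0$ such that if $\Pi V^L_\omega \Pi \ge c_1\Pi$, then $H^L_\omega$ has no eigenvalue in $(-a, c_2\delta)$.
\end{lemma}

\begin{proof}
Write $V = V^L_\omega$.
Let $\psi$ be in the form domain and orthogonal to the negative spectral subspace of $H_0^L$.
Split it as $\psi_1 + \psi_2$ with $\psi_1 = \Pi\psi$.
Then
\[
\langle \psi, H^L_\omega \psi \rangle \ge \delta \|\psi_2\|^2 + \|V^{1/2}\psi\|^2,
\]
while
\[
c_1 \|\psi_1\|^2 \le \|V^{1/2}\psi_1\|^2 \le 2\|V^{1/2}\psi\|^2 + 2\|U\|_\infty \|\psi_2\|^2.
\]
Together these give $\langle \psi, H^L_\omega\psi\rangle \ge c_2\delta\|\psi\|^2$ on a subspace of codimension $j_0L^d$.
By the max-min principle, the eigenvalue of index $j_0L^d+1$ is at least $c_2\delta$.
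The earlier ones are at most $-a$ by \eqref{eq:count}.
\end{proof}

For the lower bound we need a wave packet on a nearly maximal box.
Where bands touch, the eigenvector may vary rapidly across the box, so some care is required.

\begin{lemma} \label{lem:packet}
For all small $\eps$ there are a unit vector $\psi \in \ran \one_{[0,\eps]}(H_0)$ and a matrix $B$, with $\|B\| \le C$ and $|\det B| \ge c\,\eps^\kappa$, such that for every $k$,
\begin{equation} \label{eq:decay}
\|\psi\|_{L^2(n+Q)} \le C_k |\det B|^{1/2} (1 + |B^\top n|)^{-k}, \qquad n \in \Z^d.
\end{equation}
The constants $C_k$ do not depend on $\eps$.
\end{lemma}

\begin{proof}
By definable choice there is a definable family of affine maps $T_\eps(t) = \theta_\eps + B_\eps t$ with $T_\eps([0,1]^d) \subset S_\eps$ and $|\det B_\eps| \ge b(S_\eps)/2$.
The $\theta_\eps$ and $B_\eps$ are bounded.

Cover $[-2\pi,2\pi]^d$ by finitely many closed cubes, each contained in the domain of a frame as in Lemma~\ref{lem:band}\ref{band:matrix}.
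For each $(t,\eps)$, choose definably a cube that contains $T_\eps(t)$, and a unit eigenvector $z(t,\eps)$ for the smallest eigenvalue of the corresponding matrix $A(T_\eps(t))$.
By Appendix~\ref{app:suban}\ref{sub:puiseux} there is a closed ball $J \subset (0,1)^d$ such that, for $t \in J$ and small $\eps$, the chosen cube is always the same and each $t$-derivative of $z$ is bounded uniformly in $\eps$.
Then
\[
v_\eps(t) = \sum_j z_j(t,\eps)\, w_j(T_\eps(t))
\]
is a unit eigenvector of $H(T_\eps(t))$ with eigenvalue in $[0,\eps]$.
Each of its $t$-derivatives is bounded in $\Hcal$, uniformly in $\eps$.
Shrinking $J$, we may assume that every $T_\eps(J)$ has diameter less than one.

Fix a smooth function $\chi$ supported in $J$ with $\|\chi\|_2^2 = (2\pi)^{-d}$.
Write $B = B_\eps$ and let
\[
\psi(x) = |\det B|^{1/2} \int_J \chi(t)\, e^{\ii T_\eps(t)\cdot x}\, v_\eps(t)(x) \, dt.
\]
By \eqref{eq:floquet}, this is a unit vector in $\ran\one_{[0,\eps]}(H_0)$.
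For $x \in Q$,
\[
\psi(x+n) = |\det B|^{1/2} e^{\ii\theta_\eps\cdot n} \int_J e^{\ii t \cdot B^\top n} \Big( \chi(t)\, e^{\ii T_\eps(t)\cdot x}\, v_\eps(t)(x) \Big) dt.
\]
Each $t$-derivative of the expression in parentheses is uniformly bounded in $L^2(Q)$.
Integration by parts gives \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ids}]
Let $\nu_L(I) = L^{-d}\, \E \tr \one_I(H^L_\omega)$.
By \eqref{eq:count} we have $\nu_L((-a,0)) = 0$.
Letting $D \to \infty$ in Lemma~\ref{lem:periodic}, for compact intervals in $(-a,0)$, we find that
\begin{equation} \label{eq:no-states}
\nu((-a,0)) = 0.
\end{equation}

\textit{1. The upper bound.}
Take $D = \lceil \eps^{-d-2} \rceil$, $L = D^2$, and $\delta = 3\eps/c_2$.
Then \eqref{eq:range} holds for small $\eps$.
Since $H^L_\omega \ge H^L_0$, at most $CL^d$ eigenvalues of $H^L_\omega$ lie below $1$.
By Lemmas~\ref{lem:periodic}, \ref{lem:sampling}, and \ref{lem:lifting},
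\[
N(\eps) \le C\nu_L([-\eps,2\eps]) + Ce^{-cD\eps^2} \le C\exp\big(-c/M(S_{2\delta})^4\big) + C\exp(-c\,\eps^{-d}).
\]
The second term can be absorbed into the first, because $M(S_{2\delta})^4 \ge c\,\eps^{d/2}$ by \eqref{eq:knapp} and \eqref{eq:exponents}.

\textit{2. The lower bound.}
Let $\psi$ and $B$ be as in Lemma~\ref{lem:packet}.
Since $B$ is bounded, comparing lattice points with the unit cubes around them shows that
\begin{equation} \label{eq:lattice}
\big|\{n \in \Z^d \colon |B^\top n| \le s\}\big| \le C s^d / |\det B|, \qquad s \ge 1.
\end{equation}
Summing \eqref{eq:decay} over dyadic ranges of $|B^\top n|$, with $k$ large depending on $\eta$, we get
\begin{equation} \label{eq:tails}
\sum_{|B^\top n| > \eps^{-\eta}} \|\psi\|^2_{L^2(n+Q)} \le C\eps^2 \qquad \text{and} \qquad \sum_{n \in \Z^d} \|\psi\|_{L^2(n+Q)} \le C\eps^{-\kappa/2}.
\end{equation}
Let $\mathcal E$ be the event that $\omega_n \le \eps$ whenever $|B^\top n| \le 2\eps^{-\eta}$.
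Since $u$ has compact support and $\eps$ is small, on $\mathcal E$ we have $V_\omega \le \eps\|U\|_\infty$ on every cell $n+Q$ with $|B^\top n| \le \eps^{-\eta}$.
By \eqref{eq:tails}, $\|H_\omega\psi\| \le C_1\eps$ on $\mathcal E$, for some constant $C_1$.
With $I = [-2C_1\eps, 2C_1\eps]$, the spectral theorem gives $\|\one_I(H_\omega)\psi\|^2 \ge 3/4$ on $\mathcal E$.

By stationarity, the expected squared Hilbert--Schmidt norm of $\one_I(H_\omega)\one_{n+Q}$ equals $\nu(I)$ for every $n$.
Minkowski's inequality and \eqref{eq:tails} therefore yield
\[
\tfrac34 \Prob(\mathcal E) \le \E \|\one_I(H_\omega)\psi\|^2 \le \nu(I) \Big( \sum_{n} \|\psi\|_{L^2(n+Q)} \Big)^2 \le C\eps^{-\kappa}\nu(I).
\]
By \eqref{eq:no-states}, $\nu(I) = N(2C_1\eps)$ for small $\eps$.
Using \eqref{eq:lattice} and then \eqref{eq:single-site}, we conclude that for small $\eps$,
\[
N(2C_1\eps) \ge c\,\eps^\kappa\, \Prob(\omega_0 \le \eps)^{C\eps^{-\kappa-d\eta}} \ge \exp\big(-\eps^{-\kappa-(d+2)\eta}\big).
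\]
As $\eta > 0$ is arbitrary, this proves the lower bound.
\end{proof}

\appendix

\section{Subanalytic sets and stratifications} \label{app:suban}

We call a subset of $\R^k$ \emph{definable} if it is globally subanalytic, that is, subanalytic in the projective compactification.
For bounded sets this is the same as being subanalytic.
A map is definable if its graph is.
A \emph{definable family} is the collection of fibers of a definable subset of $\R^l \times \R^k$.
See \citet{BierstoneMilman1988} and \citet{DriesMiller1996}.
We use the following facts.

\begin{enumerate}[label=(\roman*)]
\item Semialgebraic sets are definable, and so is the restriction to a compact cube of a function analytic near that cube.
A set described by a first-order formula in terms of definable sets is definable.
The boundary of a definable subset of $\R^k$ has dimension less than $k$.
From a definable family of nonempty sets one can select a point of each, definably in the parameter (\emph{definable choice}).
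See \citet{DriesMiller1996}.

\item \label{sub:strata} Let $\Sigma$ be compact and definable of dimension $k$.
The points near which $\Sigma$ is not a $k$-dimensional analytic submanifold form a compact definable set of smaller dimension.
See \citet[Section~7]{BierstoneMilman1988}.

\item \label{sub:limits} Suppose a sequence of compact sets from one definable family, all of dimension at most $k$, converges in the Hausdorff metric.
Then the limit is definable and has dimension at most $k$.
See \citet{LionSpeissegger2004} and \citet{Dries2005}.

\item \label{sub:puiseux} A positive definable function on $(0,\eps_0)$ is asymptotic to $c\,\eps^q$ as $\eps \to 0$, with $q$ rational.
If $F$ is a bounded definable map on $[0,1]^d \times (0,\eps_0)$, there are a closed ball $J \subset (0,1)^d$ and an integer $p \ge 1$ such that, for $t \in J$ and small $s > 0$, $F(t,s^p)$ agrees with a map analytic near $J \times \{0\}$.
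This is the Puiseux theorem with parameters of \citet{Pawlucki1984}, combined with analytic cell decomposition.

\item \label{sub:resolution} Let $F \not\equiv 0$ be real-analytic near a point of $\R^d$.
There is a proper analytic map $\varpi$ from a $d$-dimensional analytic manifold onto a neighborhood of the point, which is an isomorphism over $\{F \ne 0\}$, with the following property.
Every point of the manifold is the center of a chart in which $F \circ \varpi$ and $\det D\varpi$ are monomials times nonvanishing analytic functions.
See \citet{Hironaka1964} and \citet[Chapter~2]{Watanabe2009}.
\end{enumerate}

\section{Decoupling and concentration} \label{app:ineq}

The first result is the case $p = 4$ of the main theorem of \citet{GMO2024}.
Their overlap bound is logarithmic in $\delta$; the weaker form below is all we use.
There is no curvature assumption on $\phi$.

\begin{theorem} \label{thm:decoupling}
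Let $\phi \in C^\infty(\R^2)$ and $\eta > 0$.
There is a constant $C$ such that for every $0 < \delta < 1/2$ there is a finite family $\Pcal$ of parallelograms with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\sum_{P \in \Pcal} \one_P \le C\delta^{-\eta}$.
\item For each $P \in \Pcal$ there is an affine function $\ell_P$ with $|\phi - \ell_P| \le C\delta$ on $P$.
\item If $f \in L^2(\R^3)$ has spectrum in $\{\xi' \in [0,1]^2, \ |\xi_3 - \phi(\xi')| \le \delta\}$, and $f_P$ denotes its Fourier restriction to $P \times \R$, then
\[
\|f\|_4 \le C\delta^{-\eta} \Big( \sum_{P \in \Pcal} \|f_P\|_4^2 \Big)^{1/2}.
\]
\end{enumerate}
\end{theorem}

The next result is the matrix Chernoff bound; see \citet[Theorem~1.1]{Tropp2012}.

\begin{theorem} \label{thm:chernoff}
Let $Y$ be a finite sum of independent positive semidefinite random $r \times r$ matrices, each of norm at most $K$.
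If $\E Y \ge \mu I$ with $\mu > 0$, then $Y \ge (\mu/2) I$ with probability at least $1 - re^{-\mu/(8K)}$.
\end{theorem}

The last one is the standard consequence for convex sets of the convex distance inequality of \citet[Theorem~4.1.1]{Talagrand1995}.

\begin{theorem} \label{thm:talagrand}
Let $\omega$ be a random vector in $[0,1]^k$ with independent coordinates, and let $\mathcal G \subset [0,1]^k$ be closed and convex.
Then, for the Euclidean distance and all $t \ge 0$,
\[
\Prob(\omega \in \mathcal G)\, \Prob(\dist(\omega,\mathcal G) \ge t) \le e^{-t^2/4}.
\]
\end{theorem}

\section{Periodic approximation} \label{app:periodic}

Estimates of the following kind are due to \citet{Klopp1999}.
We include a short proof of the version we need.
Recall that $\nu_L(I) = L^{-d}\,\E\tr\one_I(H^L_\omega)$.

\begin{lemma} \label{lem:periodic}
There are $c, C > 0$ with the following property.
Let $I \subset [-1,1]$ be a closed interval, let $0 < \eps \le 1$, and let $I^\eps$ be the closed $\eps$-neighborhood of $I$.
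Then for every integer $D \ge C$ and $L = D^2$,
\[
\nu(I) \le C\nu_L(I^\eps) + Ce^{-cD\eps^2}.
\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation} \label{eq:moments}
\Big| \int e^{-tE} \nu(dE) - \int e^{-tE} \nu_L(dE) \Big| \le Ce^{Ct - cL}, \qquad t \ge 1.
\end{equation}
By stationarity, each of the two integrals is the expected integral over $Q$ of a heat kernel on the diagonal.
Express these kernels as sums over paths, by the Feynman--Kac formula on $\R^d$ and by the exponential series on $\Z^d$.
The paths start in $Q$. They are closed in the first case, and closed modulo $L\Z^d$ in the second.
Paths that stay within distance $L/4$ of the origin see potentials with the same law in both cases, so their contributions cancel.

On $\R^d$ the other paths contribute at most $Ce^{Ct - cL^2/t}$, by Gaussian bounds, and $L^2/t \ge 2L - t$.
On $\Z^d$ the Fourier coefficients of $h$ decay exponentially, so $K = \sum_n |\hat h(n)| e^{c|n|}$ is finite for some $c > 0$.
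The other paths then contribute at most $2e^{-cL/4}e^{(K+1)t}$.
This proves \eqref{eq:moments}.

Fix $E_0 \ge 2$ such that all the operators are bounded below by $-E_0$, and let $y(E) = e^{-E-E_0}$.
By \eqref{eq:moments}, the integrals $\int y\,d\nu$ and $\int y\,d\nu_L$ are bounded by a constant.
Consider the Bernstein polynomial
\[
p(y) = \sum_{k \colon k/D \in y(I^{\eps/2})} \binom Dk y^k (1-y)^{D-k}.
\]
It maps $[0,1]$ into $[0,1]$, and the absolute values of its coefficients sum to at most $3^D$.
By Hoeffding's inequality, $p(y(E)) \ge 1 - 2e^{-cD\eps^2}$ for $E \in I$, and $p(y(E)) \le 2e^{-cD\eps^2}$ for $E \in [-E_0,\infty) \setminus I^\eps$.
Applying \eqref{eq:moments} with $t = 1,\ldots,D+1$, we obtain
\begin{align*}
\int_I y\,d\nu &\le \int y\,p(y)\,d\nu + Ce^{-cD\eps^2} \\
&\le \int y\,p(y)\,d\nu_L + Ce^{CD - cD^2} + Ce^{-cD\eps^2} \le \nu_L(I^\eps) + Ce^{-cD\eps^2}.
\end{align*}
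Since $y \ge c$ on $I$, the lemma follows.
\end{proof}

\end{document}
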